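# Sharp minimax rates for the interaction function of a mean-field particle system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, how accurately the interaction function of $N$ diffusing particles can be estimated in $L^2$ from one trajectory of length $T$. For periodic interactions of Sobolev smoothness $s$ in dimension $d$, and a positive initial law whose Fourier coefficients decay like $|k|^{-\beta}$, the minimax squared risk is
$$\min\{N^{-2s/(2s+2\beta+2+d)},\ T^{-2s/(2s+d)}\}$$
for all $N\ge2$ and $T\ge1$. No smallness, convexity or mixing assumption is made. We also find the sharp rates for supersmooth and uniform initial laws, and for non-periodic interactions on $\mathbb R^d$ at fixed $T$. The main tool is a coercivity inequality that holds uniformly in $N$ for every bounded measurable interaction.

## 1. Introduction

We observe on $[0,T]$ one trajectory of the system in $\mathbb R^d$
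$$dX^i_t=(\varphi\star\mu^N_t)(X^i_t)\,dt+dW^i_t,\qquad \mu^N_t=\frac1N\sum_{j=1}^N\delta_{X^j_t},\qquad 1\le i\le N,\tag{1}$$
and wish to estimate $\varphi:\mathbb R^d\to\mathbb R^d$. Unless stated otherwise, the $X_0^i$ are i.i.d. with law $\mu_0$. For bounded measurable $\varphi$, Girsanov's theorem gives a unique law $P_\varphi$, which is Markov.

### Previous results

- Belomestny, Podolskij and Zhou [1] study least squares for (1) with $d=1$ and $T$ fixed. For Gaussian $\mu_0$ and a class whose main example is periodic $\varphi$, they obtain the rate $\sqrt{\log N/N}$. The loss is a weak norm $\|\cdot\|_\star$ that measures the drift rather than $\varphi$. In $L^2$ they give a logarithmic lower bound in a stationary i.i.d. model, and no upper bound.
- Della Maestra and Hoffmann [2] and Yao, Chen and Yang [3] obtain optimal rates for the drift. For $\varphi$ itself they prove consistency, as does [4].
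- From one snapshot near equilibrium in $d=1$, under convexity assumptions, [5] obtains optimal logarithmic rates. In a related model, [6] obtains polynomial rates under an integrability condition on the ratio of the Fourier transforms of $\varphi$ and the invariant law.
- Nickl, Pavliotis and Ray [7] (see also [8]) observe the periodic mean-field PDE with regression noise. They show that a positive, rough initial law allows some polynomial rate. Our hypothesis in Theorem 1(a) is modelled on theirs.
- For fixed $N$ and many independent copies of the system, Lu, Maggioni and Tang [9] obtain near-optimal rates. Wang, Seroussi and Lu [10] obtain optimal rates in a static version, and ask what happens as $N$ grows. Both rely on a *coercivity condition*, which has been verified for special classes of dynamics [11, 12].
- Chen [13] obtains the optimal rate jointly in $N$ and $T$ for linear interactions.

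To my knowledge, matching nonparametric upper and lower bounds for $\varphi$ in the model (1) were not known, either as $N\to\infty$ or jointly in $(N,T)$.

### New results

Put $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$ and $\hat\mu(\xi)=\int e^{-\mathrm i\xi\cdot x}\mu(dx)$. "Periodic" means $2\pi\mathbb Z^d$-periodic. For $f=\sum_kf_ke^{\mathrm ik\cdot x}$, let $\|f\|^2=\sum|f_k|^2$ and $\|f\|_s^2=\sum\langle k\rangle^{2s}|f_k|^2$. For compactly supported $f$, the same symbols denote the $L^2(\mathbb R^d)$ and $H^s(\mathbb R^d)$ norms.

Fix $s>d/2$ and an arbitrary $R>0$, and define
$$\Theta=\{\varphi\text{ periodic}:\ \varphi_0=0,\ \|\varphi\|_s\le R\},\qquad \mathcal R(N,T)=\inf_{\tilde\varphi}\sup_{\varphi\in\Theta}E_\varphi\|\tilde\varphi-\varphi\|^2,$$
$$r_T=T^{-\frac{2s}{2s+d}},\qquad r_{N,\beta}=N^{-\frac{2s}{2s+2\beta+2+d}}.$$
Call $\mu_0$ *positive* if its image on the torus dominates a positive multiple of Lebesgue measure.

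**Theorem 1.** The following hold for all $N\ge2$ and $T\ge1$, with constants independent of $N$ and $T$.

**(a)** If $\mu_0$ is positive and $|\hat\mu_0(k)|\asymp\langle k\rangle^{-\beta}$ on $\mathbb Z^d$, with $\beta\ge0$, then
$$\mathcal R(N,T)\asymp\min\{r_{N,\beta},\,r_T\}.$$
The least squares estimator of Section 5, which does not use $\mu_0$ or $\beta$, attains this rate. The lower bound also holds on every fixed $\|\cdot\|_s$-ball contained in $\Theta$.

**(b)** If $\mu_0$ is positive and $ce^{-C|k|^\gamma}\le|\hat\mu_0(k)|\le Ce^{-c|k|^\gamma}$ with $\gamma>0$, then
$$\mathcal R(N,T)\asymp\min\{(\log N)^{-2s/\gamma},\,r_T\}.$$

**(c)** If $\mu_0$ is uniform on the torus, then $\mathcal R(N,T)\asymp r_T$.

**(d)** For every $\mu_0$, we have $\min\{r_{N,0},r_T\}\lesssim\mathcal R(N,T)\lesssim r_T$.

The rates are those of a Gaussian sequence model in which frequency $k$ carries information
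$$N|\hat\mu_0(k)|^2|k|^{-2}+T.$$
The first term comes from an initial time layer of length $|k|^{-2}$. The second comes from fluctuations that vanish in the mean-field limit.

Thus $N$ and $T$ do not multiply. In case (c) the mean-field limit contains no information about $\varphi$, yet $\varphi$ can be estimated, at the same rate for every $N\ge2$. By (a) and (d), an equal mixture of a point mass and the uniform law is a rate-optimal initial law.

**Theorem 2.** Fix $T\ge1$ and let $N\ge2$.

**(a)** Suppose that $\mu_0$ has a density bounded away from zero on compact sets, and that $|\hat\mu_0(\xi)|\asymp\langle\xi\rangle^{-\beta}$ and $|\nabla\hat\mu_0(\xi)|\lesssim\langle\xi\rangle^{-\beta}$ on $\mathbb R^d$. Over the class $\{\operatorname{supp}\varphi\subset[-1,1]^d,\ \|\varphi\|_s\le R\}$, the minimax squared $L^2(\mathbb R^d)$ risk is of order $r_{N,\beta}$.

**(b)** Suppose that $\mu_0=\mathcal N(0,\zeta^2I)$, and let $\varrho=\mathcal N(0,2\zeta^2I)$ be the law of $X^1_0-X^2_0$. Over the class $\{\|\varphi\|_\infty\le R,\ \operatorname{Lip}\varphi\le R\}$, the minimax squared $L^2(\varrho)$ risk is of order $1/\log N$.

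Part (a) covers the Laplace law, and all laws with $\hat\mu_0=\langle\xi\rangle^{-\beta}$, $\beta>0$. Part (b) is the setting of Assumptions 1 and 2 of [1].

**Theorem 3 (coercivity).** Let $\varphi$ be measurable with $|\varphi|\le B$. Let $N\ge2$, and let $(X^i_0)_i$ have an arbitrary joint law. Let $f$ be measurable with $|f|\le1$, and assume one of the following:

- **(i)** $f$ is periodic with mean zero;
- **(ii)** $f$ is supported in $\{|x|\le A\}$, and $P(|X_0^i-X_0^j|\le A)\ge\frac12$ for all $i,j$.

Then, for every $i$ and $t\in[\frac12,1]$,
$$E_\varphi\min\{N|(f\star\mu_t^N)(X^i_t)|^2,\,1\}\ \ge\ c\,\|f\|^2,$$
where $c>0$ depends only on $d$, $B$ and, in case (ii), $A$.

The scaling in $N$ is sharp, as independent uniform particles show.

Suppose the initial positions are i.i.d. with a bounded density. By Lemma 4 below, the time-averaged law $\rho_T$ of $X^1_t-X^2_t$ then has a bounded density, so $\|f\|\gtrsim\|f\|_{L^2(\rho_T)}$. For such initial laws and $T\ge1$, case (ii) therefore proves the coercivity condition of [9] for every bounded interaction, on the space of all bounded functions supported in a given ball.

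### Notation

Constants $c,C$, and those implicit in $\lesssim$, depend only on the fixed parameters in the hypotheses. We write $\mathcal E$ for the stochastic exponential and $G_t$ for the density of $\mathcal N(0,tI)$. Put
$$Q(f)=\sum_i\int_0^T|(f\star\mu^N_t)(X^i_t)|^2dt,\qquad \ell(\psi)=\sum_i\int_0^T(\psi\star\mu^N_t)(X^i_t)\cdot dX^i_t-\tfrac12Q(\psi).$$
Here $\ell$ is the log-likelihood, and
$$\ell(\varphi+f)-\ell(\varphi)=M(f)-\tfrac12Q(f),\qquad \mathrm{KL}(P_\varphi\|P_{\varphi+f})=\tfrac12E_\varphi Q(f).\tag{2}$$
In (2), $M(f)$ is the terminal value of a centred $P_\varphi$-martingale with quadratic variation $Q(f)$.

## 2. A density bound

Bounds of the following type are classical [14]. We include the proof because our drifts are not Markovian.

**Lemma 4.** Let $Y_t=y+\int_0^tb_r\,dr+\sigma W_t$, where $\sigma\in\{1,\sqrt2\}$ and $|b|\le B$. Assume $b$ is progressively measurable for a filtration in which $W$ is a Brownian motion. For $0<t\le1$, $Y_t$ has a density $p_t$ with
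$$c\,e^{-C|z-y|}\le \frac{p_t(z)}{G_{\sigma^2t}(z-y)}\le C\,e^{C|z-y|}.$$

*Proof.* We may take $\sigma=1$ and $y=0$. Let $P^0$ be the Girsanov measure under which $Y$ is a Brownian motion. The ratio equals $E^0[\mathcal E(\int b\cdot dY)_t\mid Y_t=z]$.

Given $Y_t=z$, we have $dY_r=\frac{z-Y_r}{t-r}dr+dW'_r$ for a Brownian motion $W'$. Hence the exponential equals $\mathcal E(\int b\cdot dW')_t\,e^H$, where
$$|H|\le B|z|+B\int_0^t\frac{|Y_r-rz/t|}{t-r}\,dr.$$
The numerator is the modulus of a centred Brownian bridge. By Minkowski's inequality, the integral has $L^q$ norm at most $C\sqrt q$ for all $q\ge1$. Cauchy–Schwarz now gives the upper bound, and Jensen's inequality the lower bound. ∎

We use three consequences, obtained by conditioning on the initial state.

- For $t\in[\frac14,1]$, the density of $Y_t$ is at most $C$, and its periodization lies between $c$ and $C$.
- If $Y_0$ has a positive law, the periodized density of $Y_t$ is at least $c$ for all $t\in(0,1]$.
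- If $Y_0$ has a density locally bounded away from zero, so does $Y_t$, uniformly in $t\le1$.

## 3. Proof of Theorem 3

By choosing a coordinate of $f$ with the largest norm, we may assume that $f$ is scalar. Fix $i$ and $t$, write $P=P_\varphi$, and put
$$S=\sum_{j=1}^Nf(X^i_t-X^j_t),\qquad q=E\min\{S^2/N,1\}.$$
We must show $q\ge c\|f\|^2$. For each $j\neq i$ we construct a random variable that detects the $j$-th summand of $S$. We then show that these variables are almost orthogonal.

**Step 1: the heat flow.** Let $u_r=e^{(t-r)\Delta}f$. By Plancherel's identity,
$$\int_0^t\|\nabla u_r\|^2dr\le\tfrac12\|f\|^2.\tag{3}$$
If $Y$ is $X_0^i-X_0^j$ plus $\sqrt2$ times an independent Brownian motion, then also
$$E\int_{1/4}^t|\nabla u_r(Y_r)|^2dr\ge c\|f\|^2.\tag{4}$$
In case (i), this follows from the lower bound on the periodized density and
$$\int_0^{1/4}\|\nabla e^{r\Delta}f\|^2dr=\tfrac12\sum_{k\ne0}(1-e^{-|k|^2/2})|f_k|^2\ge c\|f\|^2 .$$
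In case (ii), $|\hat f|\le C\|f\|$, so a small fixed ball around $0$ carries at most half of $\int|\hat f|^2$. The last inequality therefore holds with a Fourier integral in place of the sum. By Young's inequality, the region $|x|>A+A'$ contributes at most
$$\|f\|^2\sup_{r\le1/4}\|\nabla G_{2r}\|^2_{L^1(|x|>A')}.$$
For a large constant $A'$, this is at most half of the total. On the remaining ball, the density of $Y_r$ is bounded below for $r\in[\frac14,1]$. This proves (4).

**Step 2: removing particle $j$.** Fix $j\ne i$. Let $F^l$ be the drift of $X^l$ in (1). For $l\ne j$, let
$$F^l_{(j)}=F^l-N^{-1}\varphi(X^l-X^j),$$
which does not depend on $X^j$.

Define a law $\tilde P_j$ with the same initial distribution as $P$. Under it, each particle $l\neq j$ has drift $F^l_{(j)}$, and particle $j$ has drift $F^i_{(j)}$, the same as particle $i$. Let $\tilde W^l$ be the driving Brownian motions under $\tilde P_j$.

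The particles $l\ne j$ form an autonomous system. By uniqueness in law, $\tilde W^j$ is therefore independent of
$$\mathcal G_j=\sigma(X_0;\ X^l_r,\ l\ne j,\ r\le t).$$
Moreover $Y:=X^i-X^j=Y_0+\tilde W^i-\tilde W^j$. Define
$$h_r=-1_{\{r\ge1/4\}}\nabla u_r(Y_r),\qquad M_j(r)=\int_0^rh\cdot d\tilde W^j,\qquad M_j=M_j(t).$$
Since $f(Y_t)=u_0(Y_0)+\int_0^t\nabla u_r(Y_r)\cdot(d\tilde W^i-d\tilde W^j)$, the Itô isometry and (4) give
$$\tilde E_j[f(Y_t)M_j]\ge c\|f\|^2.\tag{5}$$
Given $\mathcal G_j$, the process $\tilde W^j$ is a Brownian motion and $Y_r$ is Gaussian with covariance $rI$. Using (3), we obtain
$$\tilde E_j[M_j\mid\mathcal G_j]=0,\qquad \tilde E_j[M_j^2+f(Y_t)^2\mid\mathcal G_j]\le C\|f\|^2.\tag{6}$$

By Girsanov's theorem, on $[0,t]$ we have $d\tilde P_j/dP=U_jV_j$, where
$$U_j=\mathcal E\Big(\int a\cdot dW^j\Big),\qquad a=F^i_{(j)}-F^j,$$
$$V_j=\mathcal E(L_j),\qquad L_j=-\frac1N\sum_{l\ne j}\int\varphi(X^l-X^j)\cdot dW^l.$$
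Here $|a|\le2B$, and the quadratic variation of $L_j$ grows at rate at most $B^2/N$. In particular $E(U_jV_j)^2\le C$. The variable we want is $Z_j=U_jV_jM_j$.

**Step 3: correlation with $S$.** Let $\Psi$ be the projection of $\mathbb R$ onto $[-3\sqrt N,3\sqrt N]$. The variable $S_j=S-f(Y_t)$ is $\mathcal G_j$-measurable, so (6) gives
$$E[\Psi(S)Z_j]=\tilde E_j[(\Psi(S)-\Psi(S_j))M_j].$$
Since $\Psi$ is nondecreasing and $1$-Lipschitz, and $|f|\le1$,
$$|\Psi(S)-\Psi(S_j)-f(Y_t)|\le|f(Y_t)|\,1_{\{|S_j|>2\sqrt N\}}.$$
The event on the right is $\mathcal G_j$-measurable and implies $|S|>\sqrt N$. Its $P$-probability is thus at most $q$. By Cauchy–Schwarz, its $\tilde P_j$-probability is at most $C\sqrt q$. From (5) and (6),
$$E[\Psi(S)Z_j]\ge(c-C\sqrt q)\|f\|^2.\tag{7}$$

**Step 4: almost orthogonality.** Let $L=\sum_l\int\theta^l\cdot dW^l$, where $\sum_l|\theta^l|^2$ is bounded by a constant. We claim that, for every stopping time $\tau\le t$,
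$$E[e^{L_\tau}M_j(\tau)^2]\le C\|f\|^2.\tag{8}$$
Indeed, $e^{L_\tau}\le C\mathcal E(L)_\tau$. Under the measure $P'=\mathcal E(L)_tP$, both $\tilde W^j$ and $Y/\sqrt2$ are Brownian motions with bounded drift. Hence Lemma 4 and (3) give
$$E'M_j(\tau)^2\le CE'\int_0^t|h_r|^2dr\le C\|f\|^2.$$

Since $d\tilde W^j=dW^j-a\,dr$, Itô's formula yields
$$d(U_jM_j)=U_j(h+M_ja)\cdot dW^j.$$
By (8) with $L=2\int a\cdot dW^j$, this is a square-integrable $P$-martingale with second moment at most $C\|f\|^2$. For different $j$ these martingales are driven by different Brownian motions, so they are orthogonal. Thus
$$\Big\|\sum_{j\ne i}U_jM_j\Big\|_{L^2(P)}\le C\sqrt N\|f\|.$$

By convexity, $|e^y-1|\le N^{-1/2}e^{\sqrt N|y|}$. Consequently
$$(V_j-1)^2\le CN^{-1}\big(e^{2\sqrt NL_j}+e^{-2\sqrt NL_j}\big).$$
Applying (8) with $L=2\int a\cdot dW^j\pm2\sqrt NL_j$ gives
$$\|U_jM_j(V_j-1)\|_{L^2(P)}\le CN^{-1/2}\|f\|.$$
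Summing over $j$, we conclude that
$$\Big\|\sum_{j\ne i}Z_j\Big\|_{L^2(P)}\le C\sqrt N\|f\|.\tag{9}$$

**Step 5: conclusion.** If $q$ exceeds a small constant, we are done, because $\|f\|\le C$. Otherwise (7), (9) and $E\Psi(S)^2\le9Nq$ give
$$c(N-1)\|f\|^2\le E\Big[\Psi(S)\sum_{j\ne i}Z_j\Big]\le CN\sqrt q\,\|f\|.$$
Hence $q\ge c\|f\|^2$. ∎

**Corollary 5.** If $|\varphi|\le B$, $T\ge1$, and $f$ is periodic with mean zero and $|f|\le1$, then for every initial law
$$E_\varphi e^{-Q(f)}\le e^{-cT\|f\|^2}.$$

*Proof.* Let $Q_1$ be the part of $Q(f)$ coming from $[0,1]$. It is the average over $i$ and $t$ of $N|(f\star\mu^N_t)(X^i_t)|^2$. By concavity and Theorem 3, $E\min\{Q_1,1\}\ge c\|f\|^2$ from every starting configuration. Now use $e^{-x}\le1-\frac12\min\{x,1\}$ and the Markov property on $\lfloor T\rfloor$ unit intervals. ∎

## 4. Fourier modes and the initial layer

In this section $\Xi$ is $\mathbb Z^d$ or $\mathbb R^d$, and $\varphi(x)=\int_\Xi e^{\mathrm i\omega\cdot x}\nu(d\omega)$ with $|\nu|(\Xi)\le B$ and $B\ge1$. Since $s>d/2$, this covers the classes in Theorems 1 and 2(a).

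Let $\mu_t$ be the law at time $t$ of the McKean–Vlasov process
$$d\bar X=(\varphi\star\mu_t)(\bar X)\,dt+dW,\qquad\bar X_0\sim\mu_0.$$
This equation has a weak solution for every bounded measurable $\varphi$ [15].

Put $m_\xi(t)=\hat\mu^N_t(\xi)$. Itô's formula gives
$$m_\xi(t)=e^{-|\xi|^2t/2}m_\xi(0)-\mathrm i\int_0^te^{-|\xi|^2(t-r)/2}\int m_\omega(r)m_{\xi-\omega}(r)\,\xi\cdot\nu(d\omega)\,dr+z_\xi(t),\tag{10}$$
where $z_\xi$ is a stochastic convolution with $E|z_\xi(t)|^2\le1/N$. The function $\hat\mu_t(\xi)$ satisfies the same equation with $z=0$.

**Lemma 6.** Suppose $|\hat\mu_0(\xi)|\lesssim\langle\xi\rangle^{-\beta}$ on $\Xi$. For every $p\ge1$,
$$\|m_\xi(t)\|_{L^2(P_\varphi)}\lesssim N^{-1/2}+\langle\xi\rangle^{-\beta}\big(1+|\xi|^2(t\wedge1)\big)^{-p}\qquad(t\ge0),\tag{11}$$
$$|\hat\mu_t(\xi)-e^{-|\xi|^2t/2}\hat\mu_0(\xi)|\lesssim\sqrt t\,\langle\xi\rangle^{-\beta}(1+|\xi|^2t)^{-p}\qquad(t\le1).\tag{12}$$
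Moreover, from any deterministic starting configuration,
$$\operatorname{Var}m_\xi(t)\le C/N\qquad(t\le1).\tag{13}$$

*Proof.* Write $w(|\xi|,t)$ for the right side of (11). Let
$$U=\sup_{\xi,t}\frac{\|m_\xi(t)\|_{L^2}}{w(|\xi|,t)},$$
which is finite because $|m_\xi|\le1$. One of $|\omega|$ and $|\xi-\omega|$ is at least $|\xi|/2$. Therefore, for $r\le t$,
$$\|m_\omega(r)m_{\xi-\omega}(r)\|_{L^2}\le Uw(|\xi|/2,r)\le CU\big(1+|\xi|^2(t-r)\big)^pw(|\xi|,t).$$
So the middle term of (10) has $L^2$ norm at most
$$CU|\xi|\min\{t,|\xi|^{-2}\}\,w(|\xi|,t)\le CU\min\{\sqrt t,|\xi|^{-1}\}\,w(|\xi|,t).\tag{14}$$
The other two terms have norm at most $Cw(|\xi|,t)$. For $|\xi|$ above a suitable constant, the ratio defining $U$ is thus at most $C+U/2$. For smaller $|\xi|$ it is at most $C$, because then $w\ge c$. Hence $U\le C$, which is (11).

For $\hat\mu_t$, run the same argument with an arbitrary $\varepsilon>0$ in place of $N^{-1/2}$. Letting $\varepsilon\to0$ in (14) gives (12).

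For (13), take an independent copy $m'$ with the same starting configuration, and let $v(t)=\sup_\xi\|m_\xi(t)-m'_\xi(t)\|_{L^2}$. By (10),
$$v(t)\le2N^{-1/2}+2B\int_0^t(t-r)^{-1/2}v(r)\,dr.$$
The singular Gronwall inequality gives $v\le CN^{-1/2}$ on $[0,1]$. ∎

Let $b(x)=\chi(x)e^{\mathrm i\xi\cdot x}$. Here $\chi=1$ if $\Xi=\mathbb Z^d$, and $\chi\in C_c^\infty$ is fixed if $\Xi=\mathbb R^d$. In the first case $|b\star\mu^N_t|=|m_\xi(t)|$. In the second,
$$|b\star\mu^N_t|^2\lesssim\int|\hat\chi(\omega-\xi)|\,|m_\omega(t)|^2d\omega.$$
Integrate the square of (11) in time and use the rapid decay of $\hat\chi$. For every $p$, this gives
$$E_\varphi Q(b)\lesssim T+N\langle\xi\rangle^{-2\beta-2}+NT\langle\xi\rangle^{-p}.\tag{15}$$
If $Q$ is formed from the interval $[1,T]$ only, the middle term is absent.

The next lemma uses the change of measure of Lacker [15] and Della Maestra and Hoffmann [2].

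**Lemma 7.** There is $\delta=\delta(B,d)\in(0,\frac12]$ such that, for $|f|\le1$,
$$E_\varphi e^{-Q(f)}\le2e^{-N\|f\|_\star^2/4},\qquad\text{where}\quad\|f\|_\star^2=\int_0^\delta\!\!\int|f\star\mu_t|^2\,d\mu_t\,dt.$$

*Proof.* Let $\bar P$ be the law on $[0,\delta]$ of $N$ independent McKean–Vlasov processes. For $|g|\le B$, put
$$D(g)=\sum_i\int_0^\delta|g\star(\mu^N_t-\mu_t)(X^i_t)|^2dt.$$
Under $\bar P$, given $X^i_t$, the vector $N\,g\star(\mu^N_t-\mu_t)(X^i_t)$ is a sum of $N-1$ independent centred bounded vectors and one further bounded term. Apply Hoeffding's inequality, and then Jensen's inequality in $(i,t)$. This gives $\bar Ee^{6D(g)}\le2$ if $\delta$ is small enough.

We have $dP_\varphi/d\bar P=\mathcal E(L)$, where $L$ has quadratic variation $D(\varphi)$. By Cauchy–Schwarz,
$$\bar E\,\mathcal E(L)^2\le(\bar E\,\mathcal E(4L))^{1/2}(\bar Ee^{6D(\varphi)})^{1/2}\le\sqrt2.$$
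Let $y_i=\int_0^\delta|(f\star\mu_t)(X_t^i)|^2dt\in[0,\frac12]$. Then $Q(f)\ge\frac12\sum_iy_i-D(f)$. Two more applications of Cauchy–Schwarz give
$$E_\varphi e^{-Q(f)}\le2^{1/4}\big(\bar Ee^{4D(f)}\big)^{1/4}\big(\bar Ee^{-2y_1}\big)^{N/4}.$$
Finally, $e^{-2y_1}\le1-y_1$ and $\bar Ey_1=\|f\|_\star^2$. ∎

## 5. The least squares estimator

Let $(e_a)$ be the real orthonormal trigonometric basis of periodic $\mathbb R^d$-valued functions, and let $k(a)$ be the frequency of $e_a$.

- For Theorem 1, omit the constant functions and put $b_a=e_a$.
- For Theorem 2(a), put $b_a=\chi e_a$, where $\chi$ is a smooth cutoff equal to $1$ on $[-1,1]^d$ and supported in $[-2,2]^d$.

In both cases, every $\varphi$ in the class equals $\sum\theta_ab_a$ with $\sum\langle k(a)\rangle^{2s}\theta_a^2\le R_1^2$, for a known constant $R_1$. In the second case, this follows by expanding the periodization of $\varphi$.

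Let $n=\lceil(NT)^{1/(2s-d)}\rceil$ and $\psi_\theta=\sum_{|k(a)|\le n}\theta_ab_a$. Define
$$\tilde\varphi=\psi_{\tilde\theta},\qquad \tilde\theta\in\arg\max\Big\{\ell(\psi_\theta):\ \sum\langle k(a)\rangle^{2s}\theta_a^2\le R_1^2\Big\}.$$
This is the contrast of [1], optimized over a Sobolev ellipsoid.

**Proposition 8.** Let $\mathcal I$ be a deterministic nonnegative quadratic form, and let $K\ge1$. Assume:

1. $E_\varphi e^{-Q(f)}\le2e^{-\mathcal I(f)}$ for all $f\in\operatorname{span}\{\varphi,(b_a)_a\}$ with $|f|\le1$;
2. $J_a:=E_\varphi Q(b_a)\lesssim K^{2s+d}\big(1+(K/\langle k(a)\rangle)^p\big)$ for some fixed $p$.

Then $E_\varphi\,\mathcal I(\tilde\varphi-\varphi)\lesssim K^d$.

*Proof.* We use the variational (PAC-Bayes) method, as in [16]. Put
$$\tau_a=K^{-d}\langle k(a)\rangle^{-2s},\qquad v_a=\frac{\tau_a}{1+\tau_aJ_a},\qquad \pi=\bigotimes_a\mathcal N(0,\tau_a).$$
Split the sum below at $\langle k\rangle=K$. Assumption 2 and $2s>d$ then give
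$$\sum_av_aJ_a\le\sum_a\log(1+\tau_aJ_a)\lesssim K^d.\tag{16}$$

*A random perturbation.* Suppose $g\sim\bigotimes\mathcal N(0,v_a)$. The $j$-th dyadic block of $\sum g_ae_a$ is a Gaussian trigonometric polynomial with pointwise variance $O(2^{j(d-2s)})$. Its expected supremum is therefore $O(2^{j(d/2-s)}\sqrt{j+1})$. Hence $\|\psi_g\|_\infty\le C_0$ with probability at least $\frac12$, for some constant $C_0$.

Let $E_g$ denote expectation under the Gaussian law conditioned on this event. This law is symmetric, and its density is at most twice the Gaussian density. Let $\rho$ be the resulting law of $\tilde\theta+g$ given the data. Then
$$E_gQ(\psi_g)\le2\sum_av_aQ(b_a),\qquad \mathrm{KL}(\rho\|\pi)\le\log2+\tfrac12\sum_a\Big(\log\frac{\tau_a}{v_a}+\frac{\tilde\theta_a^2}{\tau_a}\Big)\lesssim K^d.\tag{17}$$
The second bound uses $v_a\le\tau_a$ and $E_gg=0$. Also, $\rho$ is supported in the deterministic set $\mathcal A=\{\theta:\|\psi_\theta-\varphi\|_\infty\le B_1\}$, for a constant $B_1\ge1$.

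*An exponential inequality.* Let $\theta\in\mathcal A$ and $f=\psi_\theta-\varphi$. Use (2), Cauchy–Schwarz, and assumption 1 for $f/(3B_1)$:
$$E_\varphi e^{(\ell(\psi_\theta)-\ell(\varphi))/4}\le\big(E_\varphi e^{M(f)/2-Q(f)/8}\big)^{1/2}\big(E_\varphi e^{-Q(f)/8}\big)^{1/2}\le\sqrt2\,e^{-c_1\mathcal I(f)},$$
where $c_1=1/(18B_1^2)$. Define
$$H(\theta)=\tfrac14(\ell(\psi_\theta)-\ell(\varphi))+c_1\mathcal I(\psi_\theta-\varphi).$$
By Jensen's inequality and Fubini's theorem, $E_\varphi\log\int_{\mathcal A}e^Hd\pi\le\log\sqrt2$.

*Conclusion.* The Gibbs variational inequality states that
$$\int H\,d\rho\le\mathrm{KL}(\rho\|\pi)+\log\int_{\mathcal A}e^Hd\pi.$$
Since $H$ is quadratic and $g$ is symmetric,
$$\int H\,d\rho\ge\tfrac14(\ell(\tilde\varphi)-\ell(\varphi))-\tfrac18E_gQ(\psi_g)+c_1\mathcal I(\tilde\varphi-\varphi).$$
Let $\varphi^{(n)}$ be the truncation of the expansion of $\varphi$ at frequency $n$. Then $\ell(\tilde\varphi)\ge\ell(\varphi^{(n)})$. Since $\|\varphi-\varphi^{(n)}\|_\infty\lesssim n^{d/2-s}$, (2) gives
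$$E_\varphi[\ell(\varphi^{(n)})-\ell(\varphi)]\ge-CNTn^{d-2s}\ge-C.$$
Take expectations and apply (16) and (17). ∎

## 6. Upper bounds in Theorem 1

When $\mu_0$ is positive, Lemma 4 and Parseval's identity give, for periodic $f$,
$$\|f\|_\star^2\gtrsim\sum_k\lambda_k|f_k|^2,\qquad\lambda_k=\int_0^\delta|\hat\mu_t(k)|^2dt.\tag{18}$$
Also, $f=\tilde\varphi-\varphi$ always satisfies $\sum_{|k|>K}|f_k|^2\lesssim K^{-2s}$.

### Part (a)

By (12), $|\hat\mu_t(k)|\gtrsim\langle k\rangle^{-\beta}$ for $t\le c\langle k\rangle^{-2}$. Hence $\lambda_k\gtrsim\langle k\rangle^{-2\beta-2}$. Take the geometric mean of the bounds in Corollary 5 and Lemma 7. Assumption 1 of Proposition 8 then holds with
$$\mathcal I(f)=c\sum_k\big(T+N\langle k\rangle^{-2\beta-2}\big)|f_k|^2.$$
Choose
$$K=\max\big\{T^{1/(2s+d)},\ N^{1/(2s+2\beta+2+d)}\big\}.\tag{19}$$
Assumption 2 follows from (15) with $p=2s+2\beta+2+d$. Moreover,
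$$\mathcal I(f)\gtrsim K^{2s+d}\sum_{|k|\le K}|f_k|^2.$$
Proposition 8 therefore gives $E_\varphi\|\tilde\varphi-\varphi\|^2\lesssim K^{-2s}=\min\{r_{N,\beta},r_T\}$.

### The logarithmic bound in part (b)

Use only the data on $[0,1]$. Apply Proposition 8 with Lemma 7, with (15) for $\beta=0$, and with $K=N^{1/(2s+2+d)}$. This yields
$$E_\varphi\|\tilde\varphi-\varphi\|_\star^2\lesssim K^d/N\le N^{-1/2}.$$
Equation (10) for $\hat\mu_t$ gives $|\partial_t\hat\mu_t(k)|\le C\langle k\rangle^2$. Hence $\lambda_k\gtrsim|\hat\mu_0(k)|^3\langle k\rangle^{-2}$.

For $|k|\le K'=c(\log N)^{1/\gamma}$ with $c$ small, we thus have $\lambda_k\gtrsim N^{-1/4}$. By (18), the risk is at most
$$C\big(N^{-1/4}+K'^{-2s}\big)\lesssim(\log N)^{-2s/\gamma}.$$

### The bound $\mathcal R\lesssim r_T$ for every initial law

This bound completes the upper bounds in (b), (c) and (d). We may assume that $T$ exceeds a large constant, since otherwise the estimator $0$ suffices. Put
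$$K=T^{1/(2s+d)},\qquad L=N^{1/(4d)}.$$

**Case 1: $T>L^{2s-d}$.** Then $N\le K^p$ for a fixed $p$. Form the least squares estimator from the data on $[1,T]$. Corollary 5 gives assumption 1 of Proposition 8 with $\mathcal I(f)=cT\|f\|^2$. The bound (15), without its middle term, gives assumption 2. The risk is therefore $O(K^d/T)=O(r_T)$.

**Case 2: $T\le L^{2s-d}$.** Now $K\le L$ and $N$ is large. We fit a trigonometric polynomial to the increments at each instant, and then divide by the observed Fourier mode.

Let $\mathsf A_t$ be the matrix with entries $N^{-1/2}e^{\mathrm il\cdot X^j_t}$, for $1\le j\le N$ and $|l|\le L$. Put
$$\Gamma_t=\mathsf A_t^*\mathsf A_t=(m_{k-l}(t))_{|k|,|l|\le L}.$$
Fix $0<|k|\le K$. From any deterministic starting configuration, and for $t\in[\frac12,1]$, we have three estimates:

- $E\Gamma_t\succeq cI$, by Lemma 4;
- $E\|\Gamma_t-E\Gamma_t\|^2_{\rm Frob}\lesssim L^{2d}/N=N^{-1/2}$, by (13);
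- $E\min\{N|m_k(t)|^2,1\}\ge c$, by Theorem 3 with $f=\cos(k\cdot x)$.

Since $N$ is large, there is a constant $\kappa>0$ such that the indicator
$$I_k(t)=1\{\Gamma_t\succeq\kappa I,\ N|m_k(t)|^2\ge\kappa\}$$
has mean at least $\kappa$ for these $t$.

Let $\Lambda_k=\int_1^TI_k\,dt$. By the Markov property, each $\int_j^{j+1}I_k\,dt\in[0,1]$ has conditional mean at least $\kappa/2$ given the past up to time $j$. At least $T/2$ such intervals lie in $[1,T]$. Chebyshev's inequality for martingale differences gives
$$P_\varphi(\Lambda_k<\kappa T/8)\lesssim1/T.\tag{20}$$
Put $\check\varphi_k=0$ on this event. Otherwise put
$$\check\varphi_k=\frac1{\Lambda_k}\int_1^T\frac{I_k(t)}{m_k(t)}\,N^{-1/2}\big(\Gamma_t^{-1}\mathsf A_t^*\,dX_t\big)_k,$$
where the matrices act separately on each of the $d$ coordinates.

The drift of $X^j$ is $\sum_{|l|\le L}\varphi_lm_le^{\mathrm il\cdot X^j}$ plus a remainder bounded by
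$$\varepsilon_t=\sum_{|l|>L}|\varphi_l||m_l(t)|.$$
When $I_k=1$, we have $\|\Gamma_t^{-1}\mathsf A_t^*\|_{\rm op}\le\kappa^{-1/2}$. Hence, at those times,
$$N^{-1/2}(\Gamma_t^{-1}\mathsf A_t^*dX_t)_k=\varphi_km_k\,dt+\alpha_k\,dt+dV_k .$$
Here $|\alpha_k|\le\kappa^{-1/2}\varepsilon_t$, and $dV_k$ is a martingale increment whose quadratic variation has rate at most $d/(\kappa N)$.

By (11) with $\beta=0$ and $p=d$, we have $\|m_l(t)\|_{L^2}\lesssim N^{-1/2}$ for $|l|>L$ and $t\ge1$. Also $\sum_{|l|>L}|\varphi_l|\lesssim L^{d/2-s}$. Therefore
$$N\,E\varepsilon_t^2\lesssim L^{d-2s}\le1/T\qquad(t\ge1).$$
Using $I_k/|m_k|^2\le N/\kappa$, the Itô isometry and (20), we obtain
$$E_\varphi|\check\varphi_k-\varphi_k|^2\lesssim\sup_{t\ge1}N\,E\varepsilon_t^2+\frac1T\lesssim\frac1T.$$
The real part of $\sum_{0<|k|\le K}\check\varphi_ke^{\mathrm ik\cdot x}$ thus has risk $O(K^d/T+K^{-2s})=O(r_T)$. ∎

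## 7. Lower bounds in Theorem 1

We use Assouad's lemma [17, Chapter 2] in the following form. Let $(g_k)_{k\in\mathcal K}$ be orthogonal functions with norms of order one, and let
$$\varphi_\theta=\varphi^\circ+h\sum_{k\in\mathcal K}\theta_kg_k,\qquad\theta\in\{\pm1\}^{\mathcal K}.$$
Suppose that changing one sign always gives Kullback–Leibler divergence at most $1$. Then the minimax squared risk over this family is at least $ch^2|\mathcal K|$.

For $K\ge1$, let $\mathcal K$ contain one point from each pair $\pm k\in\mathbb Z^d$ with $K\le|k|\le2K$. Then $|\mathcal K|\asymp K^d$. Take
$$g_k(x)=\frac k{|k|}\sin(k\cdot x),\qquad h=c_0K^{-s-d/2},$$
with $c_0$ small. Then $\|\varphi_\theta-\varphi^\circ\|_s\lesssim c_0$. By (2), the risk is $\gtrsim K^{-2s}$ as soon as
$$E_{\varphi_\theta}Q(g_k)\lesssim K^{2s+d}\qquad\text{for all }\theta\text{ and all }k\in\mathcal K,\tag{21}$$
with a constant that is uniform for small $c_0$.

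**Parts (a) and (d).** Take $K$ as in (19). Then (15) gives (21) for any centre $\varphi^\circ$ in the interior of $\Theta$. This proves the lower bound in (a), including its local form. Only the bound $|\hat\mu_0(k)|\lesssim\langle k\rangle^{-\beta}$ was used. That bound always holds with $\beta=0$, which proves (d).

**Parts (b) and (c).** Take $\varphi^\circ=0$ and let $a_K=\max_{k\in\mathcal K}|\hat\mu_0(k)|$. The Fourier measure $\nu$ of $\varphi_\theta$ is supported on $\pm\mathcal K$. Its total variation is $h|\mathcal K|$, which is at most $1/16$ when $c_0$ is small.

Let $v(t)=\max_{k\in\mathcal K}\|m_k(t)\|_{L^2}$. Bounding $|m_{k-\omega}|$ by $1$ in (10) gives the closed inequality
$$v(t)\le a_Ke^{-K^2t/2}+2N^{-1/2}+\frac K8\int_0^te^{-K^2(t-r)/2}v(r)\,dr.$$
The function $w(t)=a_Ke^{-K^2t/4}+2N^{-1/2}$ satisfies
$$\int_0^te^{-K^2(t-r)/2}w(r)\,dr\le4K^{-2}w(t).$$
Hence $\sup(v/w)\le1+\frac12\sup(v/w)$, so $v\le2w$. It follows that
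$$E_{\varphi_\theta}Q(g_k)\le N\int_0^Tv^2\,dt\lesssim T+Na_K^2K^{-2}.$$

In case (c), $a_K=0$, so (21) holds with $K=T^{1/(2s+d)}$. In case (b), it holds with
$$K=\max\{T^{1/(2s+d)},\ C(\log N)^{1/\gamma}\}$$
for a large constant $C$. This completes the proof of Theorem 1. ∎

With $\varphi^\circ=0$, all these hypotheses are gradients of even potentials. The rates are therefore unchanged if $\Theta$ is restricted to such gradients.

## 8. Proof of Theorem 2

### Part (a)

We first show that, for $f\in H^s$ supported in $[-2,2]^d$,
$$\|f\|_\star\gtrsim\|f\|_{-\beta-1}.\tag{22}$$
Put $F_t=f\star\mu_t$ and $F^0_t=f\star G_t\star\mu_0$. For $\delta'\le\delta$, let $\|\cdot\|_{\delta'}$ be the norm of $L^2([0,\delta']\times\mathbb R^d)$, and put
$$[f]^2=\int|\hat f(\xi)|^2\langle\xi\rangle^{-2\beta}\min\{\delta',|\xi|^{-2}\}\,d\xi.$$
Plancherel's identity and (12) give
$$\|F^0\|_{\delta'}\ge c_2[f],\qquad\|F-F^0\|_{\delta'}\le C\sqrt{\delta'}\,[f],$$
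with constants independent of $\delta'$. Fix $\delta'$ so that $C\sqrt{\delta'}\le c_2/4$. Then $[f]\asymp\|f\|_{-\beta-1}$.

Differentiating $\hat f(\xi)e^{-|\xi|^2t/2}\hat\mu_0(\xi)$ in $\xi$ gives
$$\big\||x|F^0\big\|_{\delta'}\lesssim\|f\|_{-\beta-1}+\sum_j\|x_jf\|_{-\beta-1}\lesssim[f].$$
The last step holds because, on the support of $f$, the function $x_j$ agrees with a fixed $C_c^\infty$ function. Multiplication by such a function is bounded on every Sobolev space.

So, for a large constant $A$, the part of $F^0$ in $\{|x|>A\}$ has norm at most $c_2[f]/4$. The part of $F$ in $\{|x|\le A\}$ then has norm at least $c_2[f]/2$. On this ball $\mu_t\ge c$, by Lemma 4. This proves (22).

*Upper bound.* Let $K=N^{1/(2s+2\beta+2+d)}$. By Lemma 7, (22) and (15), Proposition 8 applies with $\mathcal I(f)=cN\|f\|^2_{-\beta-1}$. For $f=\tilde\varphi-\varphi$, splitting frequencies at $K$ gives
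$$E_\varphi\|f\|^2\lesssim K^{2\beta+2}E_\varphi\|f\|_{-\beta-1}^2+K^{-2s}\lesssim\frac{K^{2\beta+2+d}}N+K^{-2s}\lesssim r_{N,\beta}.$$

*Lower bound.* Let $\epsilon_1$ be the first coordinate vector. Let $\chi_1$ be a smooth cutoff equal to $1$ on $[-\frac12,\frac12]^d$ and supported in $[-1,1]^d$. Repeat Section 7 with the same $K$, with $\varphi^\circ=0$, and with
$$g_k=\chi_1(x)\sin(2\pi k\cdot x)\,\epsilon_1.$$
Restrict the loss to $[-\frac12,\frac12]^d$, where the $g_k$ are orthogonal. Again $\|\varphi_\theta\|_s\lesssim c_0$, and (15) gives (21). The risk is therefore $\gtrsim K^{-2s}=r_{N,\beta}$.

### Part (b)

*Upper bound.* Let $(H_\alpha)_{\alpha\in\mathbb N_0^d}$ be the orthonormal Hermite polynomials, and put
$$c_\alpha=\int\varphi(z)H_\alpha\big(z/(\sqrt2\zeta)\big)\varrho(dz).$$
The Gaussian vectors $X_0^1$ and $X_0^1-X_0^2$ have correlation $2^{-1/2}$ in each coordinate. By Mehler's formula,
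$$E\big[(\varphi\star\mu_0)(X^1_0)H_\alpha(X^1_0/\zeta)\big]=2^{-|\alpha|/2}c_\alpha .$$
Let $\tau=N^{-1/2}$. Since $\varphi$ is bounded and Lipschitz,
$$\frac{X^i_\tau-X^i_0}{\tau}=(\varphi\star\mu_0)(X^i_0)+\frac{W^i_\tau}{\tau}+\varepsilon^i,\qquad E\big[|\varepsilon^i|^2\mid X_0^i\big]\lesssim\tau+N^{-1}.$$
Define
$$\tilde c_\alpha=\frac{2^{|\alpha|/2}}{N\tau}\sum_i(X^i_\tau-X_0^i)H_\alpha(X_0^i/\zeta).$$
Then
$$E|\tilde c_\alpha-c_\alpha|^2\lesssim2^{|\alpha|}\big(N^{-1}+(N\tau)^{-1}+\tau\big)\lesssim2^{|\alpha|}N^{-1/2}.$$
Also $\sum_\alpha|\alpha||c_\alpha|^2=2\zeta^2\int|\nabla\varphi|^2d\varrho\le C$. Truncate the estimated expansion at degree $D=\lfloor\frac14\log_2N\rfloor$. The resulting risk is at most
$$C(D+1)^dN^{-1/4}+\frac C{D+1}\lesssim\frac1{\log N}.$$

*Lower bound.* Compare $\varphi=0$ with $\psi=c_0K^{-1}\sin(Kx_1)\epsilon_1$, where $K^2=1+\zeta^{-2}\log N$. Both lie in the class when $c_0\le R$.

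Under $P_0$ the particles are independent, so $E_0|m_{K\epsilon_1}(t)|^2\le N^{-1}+e^{-\zeta^2K^2}\le2/N$. By (2), $\mathrm{KL}(P_0\|P_\psi)\le c_0^2T\le1$ for small $c_0$. On the other hand,
$$\|\psi\|_{L^2(\varrho)}^2\asymp K^{-2}\asymp\frac1{\log N}.$$
Le Cam's two-point bound [17] completes the proof. ∎
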